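\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ov}{\mathcal{O}}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}

\begin{document}

\title{Uniqueness of the minimizing unchained polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Chenciner and F\'ejoz attached a symmetry group $G_{r/s}(N,k,\eta)$ to each vertical Lyapunov family of the regular $N$-gon with equal masses. They found an interval of rotation frequencies of the frame on which the $N$-gon is the only absolute minimizer of the action with this symmetry. Their interval ends, at the latest, where the Lyapunov family is born. We prove uniqueness of the minimizer beyond that point.

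The first part contains the method. The action is a convex function of the Gram operator of the loop, so it is easily minimized in a space of infinite dimension. We show that this minimum is attained in $\R^3$. The main step is that the ground states of the horizontal linear equation are convex curves.

In the second part we treat the Eight symmetry for every odd $N$. On the whole range of frequencies between two oppositely oriented $N$-gons, the minimizer is unique up to signs. The non-horizontal minimizers form one analytic family, which joins the $N$-gon to a planar Eight. This proves Marchal's conjecture for every odd $N$, and adds minimality and uniqueness to it. Until now, the existence of a connecting branch and the uniqueness of the planar Eight were known only for $N=3$, by computer-assisted proofs. For every even $N$, we prove that the Hip-Hop minimizer is unique at every frequency for which a minimizer exists. We also show that the minimizers in several less symmetric classes have the full symmetry.

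For the remaining groups we decide when the interval of Chenciner and F\'ejoz is optimal. It is, except for $O(\log N)$ values of $(k,\eta)$. An appendix proves that the torsion is positive for the Eight and Hip-Hop families and for most others. No proof uses a computer.
\end{abstract}

\tableofcontents

\section*{SYMMETRIC LOOPS\\ AND THEIR QUADRATIC FORMS}
\addcontentsline{toc}{section}{SYMMETRIC LOOPS AND THEIR QUADRATIC FORMS}

\section{The action in a rotating frame}

\subsection{Invariant loops}

We consider $N\ge3$ unit masses in $\R^3=\C\times\R$, numbered by $\Z/N\Z$. Fix $1\le k\le N/2$ and $\eta=\pm1$, and put
$$\zeta=e^{2\pi i/N},\qquad \tau_j=2\pi k\eta j/N.$$
We choose the unit of time so that the vertical motion has period $2\pi$. By \cite[section 6.1]{CF}, the paths which become $G_{r/s}(N,k,\eta)$-invariant loops in a rotating frame are, in the inertial frame,
\begin{equation}\label{loop}
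x_j(t)=\bigl(e^{i\Omega t}\zeta^j\,w(t+\tau_j),\ z(t+\tau_j)\bigr),
\end{equation}
where $x=(w,z)$ belongs to the product $\Lambda$ of the real Hilbert spaces
\begin{align*}
\Lambda^h&=\{w\in H^1(\R/2\pi\Z,\C):\ w(t+\pi)=w(t),\ w(-t)=\overline{w(t)}\},\\
\Lambda^v&=\{z\in H^1(\R/2\pi\Z,\R):\ z(t+\pi)=-z(t),\ z(-t)=z(t)\}.
\end{align*}
The reader may take this as the definition. In the notation of \cite{CF}, where the vertical period is $1$, one has $2\pi\Omega=\varpi+2\pi r/s$. Replacing $(\eta,\Omega,w)$ by $(-\eta,-\Omega,\bar w)$ only reflects the motion and relabels the bodies, so \emph{we suppose $\Omega>0$}.

Unless otherwise stated, sums over $j$ run from $1$ to $N-1$ and integrals from $0$ to $2\pi$. Set
$$D_jw(t)=\zeta^jw(t+\tau_j)-w(t),\qquad \delta_jz(t)=z(t+\tau_j)-z(t),$$
and $\Delta_jx=(D_jw,\delta_jz)$. The distance from body $0$ to body $j$ is $r_j=|\Delta_jx|$. Up to a constant factor, the action is
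$$\A_\Omega(x)=K_\Omega(x)+\sum_j\int\frac{dt}{r_j},\qquad K_\Omega(x)=\int\bigl(|\dot w+i\Omega w|^2+\dot z^2\bigr)dt.$$
A \emph{minimizer} is an absolute minimizer of $\A_\Omega$ on $\Lambda$, collisions being allowed. If $\Omega\notin2\Z$, then $\sqrt{K_\Omega}$ is equivalent to the $H^1$ norm, and minimizers exist. The four loops $(\pm w,\pm z)$ have the same action, so uniqueness is always meant \emph{up to signs}.

We define the integer $d$ by
$$1\le d\le N,\qquad d\equiv2k\eta\pmod N.$$
The case $d=1$ is the \emph{Eight} symmetry $G_2(2n+1,n,-1)$. The case $d=N$ is the \emph{Hip-Hop} symmetry $G_1(2n,n,\pm1)$.

\subsection{The vertical frequencies}

With $\theta_j=\pi j/N$, the vertical frequencies $\omega_l\ge0$ of the unit $N$-gon are given by
$$\omega_l^2=\frac12\sum_j\frac{|\zeta^{jl}-1|^2}{|\zeta^j-1|^3}=\frac14\sum_j\frac{\sin^2l\theta_j}{\sin^3\theta_j}\qquad(l\in\Z).$$
They are even and $N$-periodic in $l$. Minkowski's inequality and $|\sin(a+b)|\le|\sin a|+|\sin b|$ give
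\begin{equation}\label{sub}
\omega_{l+m}\le\omega_l+\omega_m,\qquad \omega_d=\omega_{2k}<2\omega_k.
\end{equation}
The following lemma uses third differences, as does the proof in \cite{CF} that $\omega_l$ increases up to $l=N/2$.

\begin{lemma}\label{concave}
The sequence $\omega_1,\dots,\omega_{N-1}$ is strictly concave. In particular $\omega_k>\omega_1$ and $\omega_1+\omega_{2k-1}<2\omega_k$ if $k\ge2$.
\end{lemma}

\begin{proof}
The second differences $c_m=\omega_{m+1}^2-2\omega_m^2+\omega_{m-1}^2$ equal $\frac12\sum_j\cos(2m\theta_j)/\sin\theta_j$. Hence
$$c_{m+1}-c_m=-\sum_j\sin(2m+1)\theta_j=-\cot\frac{(2m+1)\pi}{2N}<0\quad\text{if }0<2m+1<N.$$
Fix $2\le l\le N/2$, and let $P$ be the polynomial of degree at most $2$ which equals $\omega_m^2$ for $m=l-1,l,l+1$. The sequence $\omega_m^2-P(m)$ is strictly convex for $0\le m\le l$ and vanishes at $l-1$ and $l$. So $P(0)<0$. Thus $P$ has a simple root in $(0,l-1)$, its discriminant is positive, and $P>0$ on $[l-1,l+1]$. There $(\sqrt P)''=-\mathrm{disc}(P)/4P^{3/2}<0$, whence $\omega_{l-1}+\omega_{l+1}<2\omega_l$. The other values of $l$ follow from $\omega_{N-l}=\omega_l$.
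\end{proof}

The relative equilibrium of the $N$-gon is the loop $\bar x=(R,0)$ with $R^3=\omega_1^2/\Omega^2$. Three values of $\Omega$ will matter:
$$V=\frac{\omega_1}{\omega_k}\le1,\qquad H=\frac{2\omega_1}{\omega_1+\omega_{d-1}},\qquad W=\begin{cases}2/d&\text{if }d<N,\\1&\text{if }d=N.\end{cases}$$
By (\ref{sub}), $W\le H$. The vertical Lyapunov family bifurcates at $\Omega=V$.

\subsection{What is known about the minimizers}

Extending a method of Barutello and Terracini \cite{BT}, Chenciner and F\'ejoz \cite[section 5.1]{CF} gave an interval on which $\bar x$ is the sole minimizer. Once their infima are evaluated by means of (\ref{sub}), this interval runs from $0$ to $\min(V,H)$. They asked whether each Lyapunov family reaches the inertial frame, and whether the frequency of the frame is a monotone parameter along it. They also stressed that the minimizers were not known to be unique, nor therefore to vary continuously.

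For the Eight symmetry with $N=3$, the minimizers form Marchal's $P_{12}$ family \cite{Ma,C}, and Marchal conjectured that it connects the Lagrange triangle to the Eight of Chenciner and Montgomery \cite{CM}. For odd $N$, minimizing Eights were obtained by Ferrario and Terracini \cite{FT} and, with the full symmetry, by Yu \cite{Y}. Yu also studies minimizers in rotating frames under topological constraints, and raises the questions of uniqueness and continuity. Minimizing Hip-Hops were found in \cite{CV,TV}. Degree theory yields global branches issuing from the $N$-gon \cite{GI}, but does not say where they go.

The two closest results concern $N=3$, and both use interval arithmetic. Calleja, Garc\'ia-Azpeitia, H\'enot, Lessard and Mireles James \cite{CGHLM} proved that a branch of solutions joins the triangle to an Eight. They do not show that it consists of minimizers, and its global uniqueness is noted as unproved in \cite{CCFH}. Stavriianov \cite{St} proved that the Eight is the only minimizer in its symmetry class of the planar problem, in the inertial frame. For odd $N\ge5$, the connection was conjectured on numerical grounds \cite{CGLM}.

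Our main result is Theorem~\ref{main}: for every $(N,k,\eta)$ the minimizer is unique when $0<\Omega<W$. Theorems~\ref{eight} and~\ref{hiphop} complete it for the Eight and Hip-Hop families, for all $N$. Theorem~\ref{interval} says when the bound $\min(V,H)$ is optimal for the $N$-gon itself.

\section{Lower bounds for the action}

\subsection{Calibrated solutions}

We call \emph{weights} a family of continuous positive functions $a_j$, $j\in\Z/N\Z\setminus0$, such that
\begin{equation}\label{weights}
a_j(t)=a_j(t+\pi)=a_{-j}(t+\tau_j)=a_{-j}(-t).
\end{equation}
The distances $r_j$ of any loop have these symmetries. Given weights, put $Q(x)=Q^h(w)+Q^v(z)$, where
\begin{align*}
Q^h(w)&=\int|\dot w+i\Omega w|^2-\frac12\sum_j\int a_j|D_jw|^2,\\
Q^v(z)&=\int\dot z^2-\frac12\sum_j\int a_j(\delta_jz)^2.
\end{align*}
The form $Q^h$ is Hermitian on the space $\Lambda^h\oplus i\Lambda^h$ of all $\pi$-periodic functions, and $Q^h(w_1+iw_2)=Q^h(w_1)+Q^h(w_2)$ for $w_1,w_2\in\Lambda^h$. The form $Q^v$ makes sense for all real $2\pi$-periodic functions of class $H^1$. It is invariant under $t\mapsto-t$ and $t\mapsto t+\pi$, so the four \emph{parity classes} (even or odd, $\pi$-periodic or $\pi$-antiperiodic) are $Q^v$-orthogonal.

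Integrating by parts and using (\ref{weights}), one finds that the kernels consist of the $C^2$ solutions, with the relevant symmetries, of
\begin{equation}\label{linear}
(\partial_t+i\Omega)^2w=\sum_ja_jD_jw,\qquad \ddot z=\sum_ja_j\delta_jz.
\end{equation}
A loop $x$ without collision has its own weights $a_j=r_j^{-3}$. For these weights, (\ref{linear}) is Newton's equation. We say that a solution $x$ is \emph{calibrated} if its form $Q$ is nonnegative on $\Lambda$.

\begin{lemma}\label{identity}
Let $x$ be a solution and $Q$ its form. For any loop $\tilde x$, with distances $\tilde r_j$,
\begin{equation}\label{id}
\A_\Omega(\tilde x)-\A_\Omega(x)=Q(\tilde x)+\sum_j\int\frac{(\tilde r_j-r_j)^2(\tilde r_j+2r_j)}{2r_j^3\,\tilde r_j}.
\end{equation}
Hence a calibrated solution is a minimizer. Every other minimizer then lies in $\ker Q$ and has the same mutual distances at all times. The kernel of the Hessian of $\A_\Omega$ at a calibrated solution is the set of $\xi\in\ker Q$ with $\langle\Delta_jx,\Delta_j\xi\rangle\equiv0$ for all $j$.
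\end{lemma}

\begin{proof}
From $Q(x)=0$ we get $\A_\Omega(x)=\frac32\sum_j\int r_j^{-1}$. Since $K_\Omega(\tilde x)=Q(\tilde x)+\frac12\sum_j\int\tilde r_j^2r_j^{-3}$, identity (\ref{id}) follows. For $\tilde x=x+\xi$, its second order part is
$$Q(\xi)+\frac32\sum_j\int r_j^{-5}\langle\Delta_jx,\Delta_j\xi\rangle^2.\qedhere$$
\end{proof}

The proof does not use the symmetries of $\tilde x$. We shall apply (\ref{id}) to less symmetric loops as well.

\subsection{The forms of the $N$-gon}

When $r_j$ is constant, the criterion $Q\ge0$ is that of \cite{BT,CF}. For $\bar x$ the forms are diagonal in the bases $e^{-2ipt}$ ($p\in\Z$) and $\cos qt$ ($q\ge1$ odd):
$$Q^h(e^{-2ipt})=2\pi\Bigl((\Omega-2p)^2-\Omega^2\frac{\omega_{1-pd}^2}{\omega_1^2}\Bigr),\qquad Q^v(\cos qt)=\pi\Bigl(q^2-\Omega^2\frac{\omega_{qk}^2}{\omega_1^2}\Bigr).$$
The mode $p=0$ is always in the kernel.

\begin{lemma}\label{polygon}
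The forms of $\bar x$ have the following properties.
\begin{enumerate}
\item[(a)] $Q^v$ is positive definite for $\Omega<V$, and nonnegative with kernel $\R\cos t$ for $\Omega=V$. For $\Omega>V$, $\bar x$ is not even a local minimizer.
\item[(b)] If $\Omega\le\min(V,H)$, every horizontal mode $p\ne0$ is positive, except that the mode $p=1$ is null when $\Omega=H$.
\item[(c)] If $\Omega<W$, every horizontal mode $p\ne0$ is positive.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By (\ref{sub}), $\omega_{qk}<q\omega_k$ for $q\ge3$. For $\Omega>V$, the Hessian is negative in the direction $(0,\cos t)$.

(b) Here $\Omega\omega_d<2\omega_1$. For $p\le-1$ we get $\Omega\omega_{1-pd}\le\Omega\omega_1+|p|\Omega\omega_d<(\Omega+2|p|)\omega_1$. For $p\ge1$,
$$\Omega(\omega_1+\omega_{pd-1})\le2\omega_1\Omega/H+(p-1)\Omega\omega_d\le2p\,\omega_1,$$
with equality throughout exactly when $p=1$ and $\Omega=H$.

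(c) If $\Omega<2/d$, then $\Omega\omega_{1-pd}\le\Omega|1-pd|\,\omega_1<|\Omega-2p|\,\omega_1$. If $d=N$ and $\Omega<1$, then $\omega_{1-pd}=\omega_1$ and $\Omega<|\Omega-2p|$.
\end{proof}

\subsection{Minimizing in infinite dimension}

We now allow the bodies to move in a Hilbert space. A loop becomes a sequence $(x_\nu)$ in $\Lambda$ with $\sum_\nu\|x_\nu\|_{H^1}^2<\infty$, and its distances are $r_j=(\sum_\nu|\Delta_jx_\nu|^2)^{1/2}$. Describing motions by Gram matrices goes back to Lagrange (see \cite{AC}). Relaxing a rank constraint in this way is a standard device of semidefinite programming.

The next lemma replaces the usual local deformation arguments against collisions.

\begin{lemma}\label{nocollision}
If $\sum_\nu\|x_\nu\|_{H^1}^2\le M$ and $\int r_j^{-3}\le M$, then $r_j\ge c(M)>0$. Consequently, if calibrated solutions are bounded in $H^1$ and their parameters $\Omega$ converge, a subsequence converges in $C^2$ to a calibrated solution.
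\end{lemma}

\begin{proof}
We have $|r_j(t)-r_j(t')|\le2\sqrt{M|t-t'|}$ for $|t-t'|\le1$. So if $m=\min r_j$,
$$M\ge\int_0^1(m+2\sqrt{Mt})^{-3}dt,$$
and the right side tends to infinity as $m\to0$.

For a calibrated solution, $Q^h(1)\ge0$ reads $\sum_j|\zeta^j-1|^2\int r_j^{-3}\le4\pi\Omega^2$. The distances are therefore uniformly bounded below. Equations (\ref{linear}) give a bound in $H^2$, hence convergence of a subsequence in $C^1$, and then in $C^2$. The inequality $Q\ge0$ passes to the limit.
\end{proof}

\begin{proposition}\label{relax}
Let $0<\Omega<2$. There exist weights $a_j$ whose form $Q$ is nonnegative on $\Lambda$, and a square-summable sequence $(x_\nu)$ in $\ker Q$, such that
$$a_j=\Bigl(\sum_\nu|\Delta_jx_\nu|^2\Bigr)^{-3/2}.$$
\end{proposition}

\begin{proof}
Give $\Lambda$ the Hilbert norm $\sqrt{K_\Omega}$. Every nonnegative trace class operator on $\Lambda$ can be written $P=\sum_\nu x_\nu\otimes x_\nu$, and $\mathrm{tr}\,P=\sum_\nu K_\Omega(x_\nu)$. The distances of $(x_\nu)$ depend only on $P$. Indeed $r_j(t)^2=\sum_{i=1}^3\langle Pe_i,e_i\rangle$, where the $e_i\in\Lambda$ represent the three coordinates of the linear map $x\mapsto\Delta_jx(t)$. Consider the convex functional
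$$\mathcal B(P)=\mathrm{tr}\,P+\sum_j\int\frac{dt}{r_j}.$$
A minimizing sequence is bounded in trace, so a subsequence converges in the weak operator topology. The distances converge pointwise. Fatou's lemma, applied to both terms, shows that the limit $P$ minimizes $\mathcal B$.

For $\xi\in\Lambda$ and $\varepsilon>0$, the inequality $\mathcal B(P+\varepsilon\,\xi\otimes\xi)\ge\mathcal B(P)$ reads
$$K_\Omega(\xi)\ge\sum_j\int\frac1\varepsilon\Bigl(r_j^{-1}-\bigl(r_j^2+\varepsilon|\Delta_j\xi|^2\bigr)^{-1/2}\Bigr).$$
By monotone convergence as $\varepsilon\downarrow0$, we get $K_\Omega(\xi)\ge\frac12\sum_j\int r_j^{-3}|\Delta_j\xi|^2$. The choice $\xi=(1,0)$ and Lemma~\ref{nocollision} show that the $r_j$ do not vanish. So the $a_j=r_j^{-3}$ are weights, and $Q\ge0$.

Finally, $\lambda\mapsto\mathcal B(\lambda P)$ has zero derivative at $\lambda=1$. This says $\sum_\nu Q(x_\nu)=0$, so each $x_\nu$ is in $\ker Q$.
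\end{proof}

To come back to $\R^3$, it is enough to know that $\ker Q^h$ and $\ker Q^v$ have dimension at most one.

\section{The kernels of nonnegative forms}

In this section the weights are arbitrary.

\subsection{Vertical kernels and monotone functions}

The rearrangement used below is in the spirit of Yu \cite{Y}, who proves monotonicity and planarity of minimizing chains.

\begin{lemma}\label{vertical}
Suppose $Q^v\ge0$ on $\Lambda^v$.
\begin{enumerate}
\item[(a)] Its kernel in $\Lambda^v$ has dimension at most one. A nonzero element $z$ of the kernel satisfies $\dot z\ne0$ on $(0,\pi)$.
\item[(b)] $Q^v(\phi)>0$ for every nonconstant, even, $\pi$-periodic function $\phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\|t\|\in[0,\pi]$ for the distance from $t$ to $2\pi\Z$.

First let $z\ne0$ be in the kernel and nonincreasing on $[0,\pi]$. Integrate (\ref{linear}) over $[-t_0,t_0]$, with $0<t_0<\pi$. The contributions of $(j,t)$ and $(-j,t+\tau_j)$ cancel when both times lie in this arc, so
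$$2\dot z(t_0)=\sum_j\int_{\|t\|\le t_0<\|t+\tau_j\|}a_j\,\delta_jz\,dt.$$
All the integrands are nonpositive. A nontrivial rotation of the circle cannot map the arc into itself, so there is $t$ with $\|t\|<t_0<\|t+\tau_1\|$. If $\dot z(t_0)=0$, then $\delta_1z(t)=0$, and $z$ is constant near $t_0$. The zeros of $\dot z$ thus form an open and closed subset of $(0,\pi)$. As $z$ is not constant, there are none.

Now let $\phi$ be in $\Lambda^v$, or be even and $\pi$-periodic. In both cases $|\dot\phi|$ is symmetric about $\pi/2$, so
$$\phi^*(t)=\int_{\|t\|}^{\pi/2}|\dot\phi|$$
belongs to $\Lambda^v$. It satisfies $|\dot\phi^*|=|\dot\phi|$ and $|\delta_j\phi^*|\ge|\delta_j\phi|$. Hence $Q^v(\phi)\ge Q^v(\phi^*)\ge0$.

Suppose $Q^v(\phi)=0$ with $\phi$ nonconstant. Then $\phi$ is in the kernel of $Q^v$ in its parity class, so it is $C^2$. The first step applies to $\phi^*$ and gives $\dot\phi\ne0$ on $(0,\pi)$. For even $\pi$-periodic $\phi$ this contradicts $\dot\phi(\pi/2)=0$, which proves (b). It also shows that $z\mapsto\dot z(\pi/2)$ is injective on the kernel in $\Lambda^v$, which proves (a).
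\end{proof}

\subsection{Horizontal kernels and convex curves}\label{sec:convex}

Suppose $0<\Omega<2/d$, and put
$$\beta=1-\frac{d\Omega}2\in(0,1),\quad \sigma_j=\frac{2\pi j}N,\quad u(s)=e^{is}w\Bigl(\frac{ds}2\Bigr),\quad b_j(s)=\frac{d^2}4a_j\Bigl(\frac{ds}2\Bigr).$$
The map $w\mapsto u$ identifies the $\pi$-periodic functions with
$$E=\{u\in H^1(\R/2\pi\Z,\C):\ u(s+2\pi/d)=e^{2\pi i/d}u(s)\}.$$
As $\tau_j\equiv d\sigma_j/2\pmod\pi$, the horizontal position of body $j$ is $e^{i(\Omega-2/d)t}u(2t/d+\sigma_j)$. So in a suitable frame all the horizontal projections follow the single curve $u$.

The $b_j$ are $2\pi/d$-periodic and satisfy $b_{-j}(s+\sigma_j)=b_j(s)$. Moreover
$$\frac{d^2}4Q^h(w)=\int|u'-i\beta u|^2-\Pi_b(u),\qquad \Pi_b(u)=\frac12\sum_j\int b_j(s)\,|u(s+\sigma_j)-u(s)|^2,$$
and the equation of the kernel becomes
\begin{equation}\label{magnetic}
(\partial_s-i\beta)^2u=F,\qquad F(s)=\sum_jb_j(s)\bigl(u(s+\sigma_j)-u(s)\bigr).
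\end{equation}

Write $a\wedge b=\Im(\bar ab)$ and $\langle a,b\rangle=\Re(\bar ab)$, so that $a\wedge ib=\langle a,b\rangle=-(ia)\wedge b$. Let $\Ov$ be the set of \emph{ovals}: the $u\in C^2(\R/2\pi\Z,\C)$ such that $u'\wedge u''>0$ and $u'$ has winding number $1$. This set is open in $C^2$. An oval is a simple, strictly convex, positively oriented curve. Every $u$ in the closure $\overline\Ov$ therefore satisfies
\begin{align}
(u(s)-u(s_1))\wedge(u(s_2)-u(s_1))&\ge0\quad\text{if }s_1\le s\le s_2\le s_1+2\pi,\label{c1}\\
u'(s)\wedge(u(s_1)-u(s))&\ge0\quad\text{for all }s,s_1.\label{c2}
\end{align}

The following strong maximum principle is the central step of the paper.

\begin{lemma}\label{key}
Let $0<\beta<1$, and let the $b_j$ be continuous and nonnegative, with $b_{-j}(s+\sigma_j)=b_j(s)$. A nonzero solution of (\ref{magnetic}) which belongs to $\overline\Ov$ belongs to $\Ov$.
\end{lemma}

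\begin{proof}
Put $p=u'-i\beta u$, so that $p'-i\beta p=F$. The symmetry of the $b_j$ gives $\int F=0$, hence $\int u=0$. Write $u=\sum_{m\ne0}u_me^{ims}$. We first show that the angular momentum $L=u\wedge p$ satisfies, at every point,
\begin{equation}\label{momentum}
L\ge\beta\sum_{m\ne0}\Bigl(1-\frac\beta m\Bigr)|u_m|^2>0.
\end{equation}
The hypotheses are invariant under translations of $s$, so we may work at $s=0$. On $[0,2\pi]$ define
$$U(s)=\int_0^su,\qquad \psi(s)=(2\pi-s)u(s)+U(s).$$
We compute $\int\psi\wedge F$ in two ways.

On the one hand, $\psi(0)=2\pi u(0)$, $\psi(2\pi)=0$ and $\psi'-i\beta\psi=(2\pi-s)p-i\beta U$. Integration by parts and Parseval's formula give
\begin{align*}
\int\psi\wedge F&=-2\pi L(0)-\int(\psi'-i\beta\psi)\wedge p=-2\pi L(0)-\beta\int\langle U,p\rangle\\
&=-2\pi L(0)+2\pi\beta\sum_{m\ne0}\Bigl(1-\frac\beta m\Bigr)|u_m|^2.
\end{align*}

On the other hand, let $s_j\in[0,2\pi)$ represent $s+\sigma_j$. The symmetry of the $b_j$ gives
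$$\int\psi\wedge F=-\frac12\sum_j\int b_j(s)\,\bigl(\psi(s_j)-\psi(s)\bigr)\wedge\bigl(u(s_j)-u(s)\bigr)\,ds.$$
For $0\le a<a'\le2\pi$ one has
$$\psi(a')-\psi(a)=(2\pi-a')\bigl(u(a')-u(a)\bigr)+\int_a^{a'}\bigl(u(s)-u(a)\bigr)ds.$$
By (\ref{c1}), the wedge product of this vector with $u(a')-u(a)$ is nonnegative. That product is symmetric in $a$ and $a'$. So $\int\psi\wedge F\le0$, and (\ref{momentum}) is proved.

Now $\langle u',p\rangle=|p|^2+\beta L>0$, and $u''=F+i\beta p+i\beta u'$. By (\ref{c2}), $u'\wedge F\ge0$. Therefore
$$u'\wedge u''=u'\wedge F+\beta\langle u',p\rangle+\beta|u'|^2>0.$$
In particular $u'$ does not vanish. Being a uniform limit of maps of winding number $1$, it has winding number $1$.
\end{proof}

\begin{proposition}\label{horizontal}
Let $0<\Omega<W$ and suppose $Q^h\ge0$ on $\Lambda^h$. The kernel of $Q^h$ in $\Lambda^h\oplus i\Lambda^h$ has complex dimension at most one. Hence its kernel in $\Lambda^h$ has real dimension at most one. If $d<N$, every nonzero element of the kernel gives an oval $u$.
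\end{proposition}

\begin{proof}
\emph{Case $d<N$.} We may suppose the kernel nontrivial. For $0\le\theta\le1$ put $b_j^\theta=1-\theta+\theta b_j$. Let $\mu(\theta)$ be the maximum of the compact form $\Pi_{b^\theta}$ on the sphere $\int|u'-i\beta u|^2=1$ of $E$, and let $E_\theta$ be the corresponding eigenspace. The function $\mu$ is positive and continuous. The space $E_\theta$ is a finite-dimensional complex vector space of solutions of (\ref{magnetic}) with coefficients $b_j^\theta/\mu(\theta)$. By hypothesis $\mu(1)=1$, and $E_1$ is the kernel.

Let $S$ be the set of $\theta$ for which $E_\theta$ meets $\Ov$. For $\theta\in S$, the set $E_\theta\cap\Ov$ is open in $E_\theta\setminus0$, and it is closed there by Lemma~\ref{key}. Since $E_\theta\setminus0$ is connected, all its elements are ovals. Then $u\mapsto u'(0)$ is injective on $E_\theta$, which is therefore a complex line. It remains to show that $1\in S$.

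For $\theta=0$ we have $\Pi_{b^0}(u)=2\pi N\sum_{N\nmid m}|u_m|^2$. Since $|m-\beta|>1-\beta$ for $m\ne0,1$, we get $E_0=\C e^{is}$, so $0\in S$.

Let $\theta_n\to\theta$ and take normalized $u_n\in E_{\theta_n}$. By (\ref{magnetic}), a subsequence converges in $C^2$ to a normalized $u\in E_\theta$. If all the $\theta_n$ are in $S$, then $u\in\overline\Ov$, and $u\in\Ov$ by Lemma~\ref{key}. So $S$ is closed. If $\theta\in S$, then $u\in\Ov$, and $u_n\in\Ov$ far along the subsequence. So $S$ is open, and $S=[0,1]$.

\emph{Case $d=N$.} Here $\tau_j\in\pi\Z$, $a_{-j}=a_j$ and $D_jw=(\zeta^j-1)w$. For $w$ in the kernel, $h=e^{i\Omega t}w$ satisfies $h(t+\pi)=e^{i\pi\Omega}h(t)$ and solves Hill's equation
\begin{equation}\label{hill}
\ddot h+ch=0,\qquad c=\frac12\sum_ja_j|\zeta^j-1|^2.
\end{equation}
The monodromy over the period $\pi$ has determinant $1$, and $e^{i\pi\Omega}\ne\pm1$. So the eigenspace for $e^{i\pi\Omega}$ has dimension at most one.
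\end{proof}

\paragraph{Remark} For $\beta=0$, related facts are classical. Sallee \cite{Sa} showed that a closed space curve can be stretched to a convex plane curve without shortening any chord. Connelly \cite{Co} determined the kernel of the stress form of a convex polygon with cables on its sides and struts across it. These results suggested the statement and the continuity argument. For $\beta>0$ the centrifugal term works against convexity, and inequality (\ref{momentum}) is what overcomes it.

\section*{THE FAMILIES OF MINIMIZERS}
\addcontentsline{toc}{section}{THE FAMILIES OF MINIMIZERS}

\section{Local continuation}

\subsection{Simple solutions}

Every $z\in\Lambda^v$ satisfies $\delta_jz(-\tau_j/2)=0$. A loop without collision therefore has
\begin{equation}\label{cross}
D_jw(-\tau_j/2)\ne0,
\end{equation}
and in particular $w\ne0$. We call a calibrated solution \emph{simple} if the kernel of $Q^h$ in $\Lambda^h$ is $\R w$.

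\begin{lemma}\label{simple}
Let $0<\Omega<2$. A simple solution $x=(w,z)$ is the only minimizer up to signs. If $z\ne0$, it is nondegenerate, and it belongs to a local family of simple solutions which depends analytically on $\Omega$.
\end{lemma}

\begin{proof}
By Lemma~\ref{identity}, another minimizer is of the form $(\alpha w,\tilde z)$ with $\tilde z\in\ker Q^v$, and it has the same distances. By (\ref{cross}), $\alpha=\pm1$. Then $|\delta_1\tilde z(0)|=|\delta_1z(0)|$. By Lemma~\ref{vertical}(a), the linear form $z\mapsto\delta_1z(0)$ is injective on $\ker Q^v$. So $\tilde z=\pm z$.

If $z\ne0$, an element of the kernel of the Hessian is of the form $(\alpha w,\alpha'z)$, with $\alpha|D_1w|^2+\alpha'(\delta_1z)^2\equiv0$. Evaluating at $-\tau_1/2$ and then at $0$ gives $\alpha=\alpha'=0$. The Hessian is a compact perturbation of $2K_\Omega$, so it is invertible. The action is analytic near $x$, and the implicit function theorem yields the local family.

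The form $Q^h$ of $x$ is coercive on a complement of $\R w$. This remains true for a nearby solution, whose own horizontal part is in the kernel and is transverse to that complement. Its form $Q^h$ is thus nonnegative, with a line as kernel. The same argument applies to $Q^v$, so nearby solutions are simple.
\end{proof}

The bifurcation point needs a separate argument, which is given in the appendix.

\begin{proposition}\label{torsion}
Suppose $V<H$. Near $\bar x$ and $\Omega=V$, the solutions with $z\ne0$ form a single analytic family, parametrized by small $\varepsilon\ne0$, with
$$w=R+O(\varepsilon^2),\qquad z=\varepsilon\cos t+O(\varepsilon^3),\qquad \Omega=V+\gamma\varepsilon^2+O(\varepsilon^4).$$
These solutions are simple, and the torsion $\gamma$ is positive.
\end{proposition}

\subsection{The exact interval of the $N$-gon}

\begin{theorem}\label{interval}
\begin{enumerate}
\item[(a)] If $V\le H$, the $N$-gon is a minimizer exactly for $0<\Omega\le V$. If $V<H$, it is the only minimizer there, and for $\Omega$ slightly larger than $V$ the only minimizer is the member of the Lyapunov family.
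\item[(b)] The inequality $V<H$ holds if $\eta=1$ and $k\ge2$. It also holds, for both signs of $\eta$, if $k\ge32\log(2N)$.
\item[(c)] If $H<V$, the $N$-gon is the only minimizer on some interval $0<\Omega<H+\varepsilon$ with $\varepsilon>0$.
\end{enumerate}
Thus the bound $\min(V,H)$ is optimal if and only if $\omega_1+\omega_{d-1}\le2\omega_k$.
\end{theorem}

\begin{proof}
(a) This follows from Lemmas~\ref{identity}, \ref{polygon} and~\ref{simple} and Proposition~\ref{torsion}.

(b) The inequality $V<H$ means $\omega_1+\omega_{d-1}<2\omega_k$. For $\eta=1$ it is Lemma~\ref{concave}. In general $\omega_{d-1}\le\omega_{2k}+\omega_1$, so it suffices to have $2\omega_k-\omega_{2k}>2\omega_1$.

Let $k\ge2$ and $J=\lfloor N/2k\rfloor\ge1$. For $j\le J$ we have $\sin k\theta_j\ge2k\theta_j/\pi$. Keeping only the indices $j$ and $N-j$ with $j\le J$, we get
$$4\omega_k^2-\omega_{2k}^2=\sum_j\frac{\sin^4k\theta_j}{\sin^3\theta_j}\ge\frac{16k^4}{\pi^3N}J(J+1)\ge\frac{2Nk^2}{\pi^3}.$$
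Moreover $2\omega_k+\omega_{2k}\le4k\omega_1$, and $4\omega_1^2=\sum_j1/\sin\theta_j\le N\log(2N)$. Hence
$$2\omega_k-\omega_{2k}\ge\frac{2k\,\omega_1}{\pi^3\log(2N)},$$
and we conclude since $\pi^3<32$.

(c) Here $\omega_{d-1}>\omega_1$, so $d-1\not\equiv0,\pm1\pmod N$. For $\Omega<H$ the $N$-gon is simple by Lemma~\ref{polygon}. For $\Omega=H$ it is calibrated, and $\ker Q$ consists of the loops $(A+Be^{-2it},0)$ with $A,B\in\R$. For these loops
$$D_jw=A(\zeta^j-1)+B(\zeta^{j(1-d)}-1)e^{-2it}.$$
If such a loop has the distances of $\bar x$, then $|D_1w|$ is constant, so $AB=0$. If $A=0$, summing the squared distances over $j$ gives $|B|=R$, and then $j=1$ gives $d-1\equiv\pm1$, which is excluded. So $\pm\bar x$ are the only minimizers. They are nondegenerate, because $\langle\zeta-1,D_1w\rangle\equiv0$ forces $A=B=0$.

Now take minimizers with $\Omega\to H$. They are bounded in $H^1$. By lower semicontinuity, a subsequence converges weakly and uniformly to a minimizer of $\A_H$, that is, to $\pm\bar x$. Its terms are eventually solutions without collision, and by (\ref{linear}) they converge in $C^2$. By the uniqueness statement of the implicit function theorem, they are eventually $N$-gons.
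\end{proof}

\section{Global continuation}

\subsection{Uniqueness under the $G_{r/s}(N,k,\eta)$-symmetry}

\begin{theorem}\label{main}
Let $N\ge3$, $1\le k\le N/2$, $\eta=\pm1$ and $0<\Omega<W$. Then $\A_\Omega$ has exactly one minimizer up to signs, and it has no collision.

For $\Omega\le V$ the minimizer is the $N$-gon. For $V<\Omega<W$ it is nondegenerate, and $\dot z\ne0$ on $(0,\pi)$. With a suitable choice of signs, these minimizers depend analytically on $\Omega$ and continue the Lyapunov family of Proposition~\ref{torsion}.

If $d<N$, the curve $u$ followed by the horizontal projections of the bodies is an oval.
\end{theorem}

\begin{proof}
Take the weights and the sequence $x_\nu=(w_\nu,z_\nu)$ of Proposition~\ref{relax}. By Proposition~\ref{horizontal} and Lemma~\ref{vertical}, there are $w_*\in\ker Q^h$ and $z_*\in\ker Q^v$, possibly zero, such that $w_\nu=\alpha_\nu w_*$ and $z_\nu=\alpha'_\nu z_*$, with square-summable real coefficients. The loop
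$$x=\Bigl(\bigl(\textstyle\sum_\nu\alpha_\nu^2\bigr)^{1/2}w_*,\ \bigl(\textstyle\sum_\nu\alpha_\nu'^2\bigr)^{1/2}z_*\Bigr)\in\Lambda$$
has the same distances as the sequence. So it has no collision, its own weights are the $a_j$, and it lies in $\ker Q$. It is thus a calibrated solution, and it is simple by Proposition~\ref{horizontal}. Lemma~\ref{simple} gives uniqueness.

If $\Omega\le V$, the $N$-gon is calibrated by Lemma~\ref{polygon}, so $x=\pm\bar x$. Let $\Omega>V$. By Lemma~\ref{polygon}(c) and (\ref{id}), $\bar x$ minimizes the action among horizontal loops. By Lemma~\ref{polygon}(a) it is not a minimizer. Hence $z\ne0$.

The local analytic families of Lemma~\ref{simple} consist of minimizers, so they fit together up to signs over the interval $(V,W)$. If this interval is not empty, then $V<H$ because $W\le H$, and Proposition~\ref{torsion} applies. The remaining assertions follow from Lemma~\ref{vertical} and Proposition~\ref{horizontal}.
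\end{proof}

\paragraph{Remark} The theorem goes past the bifurcation whenever $V<W$. This is always so for the Eight and Hip-Hop symmetries, but not only for them. For instance, if $N=2n\ge6$, $k=n-1$ and $\eta=-1$, then $d=2$ and $V<1=W$.

\subsection{The Eight families: $d=1$}

Let $N=2n+1$, $k=n$ and $\eta=-1$. The $\tau_j$ run over the multiples of $2\pi/N$, and $\zeta^j=e^{2i\tau_j}$. With $v(t)=e^{2it}w(t)=u(2t)$, we have $|D_jw|=|\delta_jv|$ and
$$x_j(t)=\bigl(e^{i(\Omega-2)t}v(t+\tau_j),\ z(t+\tau_j)\bigr),\qquad K_\Omega=\int|\dot v+i(\Omega-2)v|^2+\dot z^2.$$
So $(v,z)$ is a choreography in the frame rotating with frequency $\Omega-2$, and $\Omega=2$ is the inertial frame. The action is invariant under $(v,\Omega)\mapsto(\bar v,4-\Omega)$.

We impose $\int v=0$. For $\Omega\ne2$ this changes neither the minimizers nor the solutions. For $\Omega=2$ it removes the translations. With this condition, $K_\Omega$ is uniformly coercive near $\Omega=2$.

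\paragraph{The limit in the inertial frame}
As $\Omega\uparrow2$, the minimizers of Theorem~\ref{main} are bounded in $H^1$. By Lemma~\ref{nocollision}, a subsequence converges in $C^2$ to a calibrated solution $(v,z)$ with $\Omega=2$. Write $v=f+ig$, where $f$ is even, $g$ is odd, and both are $\pi$-periodic.

For $\Omega=2$, the form $Q^h$ is the sum of the values of $Q^v$ on the real and imaginary parts of $v$. Lemma~\ref{vertical}(b) therefore gives $f=0$. Moreover, $Q^v\ge0$ on the odd $\pi$-periodic functions. By (\ref{cross}), no $\delta_jg$ vanishes identically. As $\delta_1g$ has mean zero, it vanishes somewhere, and the absence of collision gives $z\ne0$. So $z$ is strictly monotone on $[0,\pi]$.

Before the limit, $v$ is an oval which is symmetric about the real axis and meets it at $t=0$ and $t=\pi/2$. Up to sign, its imaginary part first increases and then decreases on $[0,\pi/2]$. The limit $g$ has this property in the weak sense. Being a component of a solution of Newton's equations, $g$ is analytic. Hence it vanishes only on $\frac\pi2\Z$.

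It follows that the plane curve $(g,z)$ has exactly one double point, the origin, reached at $t=\pm\pi/2$. We call this solution \emph{the Eight}. It is already characterized by half of its symmetries, those used in \cite{FT}. This answers a question of \cite[section 5.2.1]{CF}.

\begin{proposition}\label{dihedral}
Let $N$ be odd and $m\ge2$. Consider the $N$-body choreographies $\Gamma\in H^1(\R/2\pi\Z,\R^m)$, in the inertial frame, such that $\Gamma(\pi-t)=-\Gamma(t)$. Among them, the minimizers of the action are exactly the loops $z\,e_1+g\,e_2$, where $(e_1,e_2)$ is an orthonormal pair.
\end{proposition}

\begin{proof}
Each coordinate of $\Gamma$ is the sum of an element of $\Lambda^v$ and an odd $\pi$-periodic function. The form $Q^v$ of the Eight is nonnegative on these two orthogonal classes. By (\ref{id}), the loops $ze_1+ge_2$ are minimizers. Moreover, any minimizer can be written $\Gamma=z\,e_1+G$, where $e_1\in\R^m$, the coordinates of $G$ are odd $\pi$-periodic elements of the kernel, and
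$$|\delta_jz\;e_1+\delta_jG|^2=(\delta_jz)^2+(\delta_jg)^2.$$

The $\pi$-antiperiodic part of this identity is $\delta_jz\,\langle e_1,\delta_jG\rangle=0$. As $\delta_jz$ has finitely many zeros, $\phi=\langle e_1,G\rangle$ satisfies $\delta_j\phi=0$ for all $j$. Then $\int\dot\phi^2=Q^v(\phi)=0$, and the odd function $\phi$ is zero. So $G\perp e_1$.

Comparing the points of parameters $-\tau_1$ and $\tau_1$ gives $|G(\tau_1)|=|g(\tau_1)|$. Comparing those of parameters $0$ and $\tau_1$ then gives $|e_1|=1$. Hence $|\delta_jG|=|\delta_jg|$ for all $j$.

By (\ref{linear}), the sum $\sum_{j=0}^{N-1}G(t+\tau_j)$ has zero second derivative. It is periodic and odd, so it vanishes, and the same holds for $g$. The configurations $(G(t+\tau_j))_j$ and $(g(t+\tau_j))_j$ are thus congruent and centred at the origin. So $G(t+\tau_j)=e(t)g(t+\tau_j)$ for a unit vector $e(t)$. The $g(t+\tau_j)$ never all vanish, so $e$ is $C^2$. Summing $Q^v$ over the coordinates of $G$, we get
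$$0=Q^v(G)-Q^v(g)=\int|\dot e|^2g^2.$$
Hence $e$ is constant.
\end{proof}

\begin{theorem}\label{eight}
Let $N=2n+1\ge3$. For every $\Omega\in(0,4)$, the action has exactly one minimizer with the symmetry $G_2(N,n,-1)$, up to signs (and translations if $\Omega=2$). It has no collision.

For $\Omega\le V$ and for $\Omega\ge4-V$, it is a regular $N$-gon. For $V<\Omega<4-V$, the minimizers are nondegenerate and form an analytic family. This family leaves the $N$-gon as its vertical Lyapunov family, passes through the planar Eight at $\Omega=2$, and ends at the $N$-gon of opposite orientation.
\end{theorem}

\begin{proof}
For $\Omega\ne2$, use Theorem~\ref{main} and the symmetry $\Omega\mapsto4-\Omega$.

For $\Omega=2$, any minimizer has $\Re v=0$ by Lemmas~\ref{identity} and~\ref{vertical}(b). Proposition~\ref{dihedral} applies to it, and the parities leave only $(\pm ig,\pm z)$.

An element of the kernel of the Hessian at the Eight is of the form $(i\phi,\alpha z)$, where $\phi$ is odd and $\pi$-periodic, $Q^v(\phi)=0$, and
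$$\delta_jg\;\delta_j\phi+\alpha(\delta_jz)^2\equiv0.$$
At a zero of $\delta_1g$ we have $\delta_1z\ne0$, so $\alpha=0$. Each $\delta_jg$ is analytic and not identically zero, so $\delta_j\phi=0$. As above, $\phi=0$.

The implicit function theorem now gives an analytic curve of solutions through the Eight, for $\Omega$ near $2$. By Lemma~\ref{nocollision}, the minimizers tend to the Eight up to signs as $\Omega\to2$ from either side. So up to signs they lie on this curve.
\end{proof}

\paragraph{Remark} The interval $(0,4)$ cannot be enlarged: at its ends the infimum of the action is $0$ and is not attained. By Proposition~\ref{torsion} and nondegeneracy, any continuous branch of symmetric solutions which leaves the $N$-gon vertically at $\Omega=V$ follows this family. In particular, for $N=3$, the branch of \cite{CGHLM} consists of absolute minimizers, and Proposition~\ref{dihedral} contains the uniqueness theorem of \cite{St}.

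\subsection{The Hip-Hop families: $d=N$}

Let $N=2n\ge4$ and $k=n$. The distances depend only on $|w|$ and $z$. The action is therefore invariant under $(w,\Omega)\mapsto(e^{-2it}w,\Omega+2)$ and $(w,\Omega)\mapsto(\bar w,-\Omega)$. For $\Omega\in2\Z$ its infimum is $0$ and is not attained. All other values reduce to $0<\Omega\le1$. The original Hip-Hop \cite{CV} corresponds to $N=4$ and $\Omega=1$.

\begin{theorem}\label{hiphop}
Let $N=2n\ge4$, with the symmetry $G_1(N,n,\pm1)$. For $0<\Omega<1$ the minimizer is unique up to signs. For $\Omega=1$ it is unique up to the signs of $z$ and of the real and imaginary parts of $h=e^{it}w$. It has no collision, and it is the $N$-gon exactly when $\Omega\le V$. The Lyapunov family continues analytically, through nondegenerate minimizers, over the whole interval $V<\Omega\le1$.
\end{theorem}

\begin{proof}
In view of Theorem~\ref{main}, only $\Omega=1$ remains. Lemma~\ref{nocollision} provides a calibrated solution as a limit when $\Omega\uparrow1$. It has $z\ne0$: otherwise $\bar x$, whose form $Q^h$ is still nonnegative, would be a minimizer, although $V<1$.

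Write $h=f+ig$, where $f$ is even, $g$ is odd, and both are $\pi$-antiperiodic. As $r_2=|\zeta^2-1|\,|h|$, the function $h$ never vanishes. Since $g(0)=f(\pi/2)=0$, both $f(0)$ and $g(\pi/2)$ are nonzero. So $f$ and $g$ are a basis of solutions of (\ref{hill}). The kernel of $Q$ consists of the loops with horizontal part $\alpha f+i\alpha'g$ and vertical part $\alpha''z$, where $\alpha,\alpha',\alpha''$ are real.

If such a loop has the same distances, then $r_2$ at $t=0$ and $t=\pi/2$ gives $\alpha,\alpha'=\pm1$, and $r_1$ gives $\alpha''=\pm1$. In the same way, the linearized conditions of Lemma~\ref{identity} give $\alpha=\alpha'=\alpha''=0$. This proves uniqueness and nondegeneracy.

The set of limit points of the family as $\Omega\uparrow1$ is connected and finite. So the family converges, and it extends analytically by the implicit function theorem.
\end{proof}

\subsection{Dropping the time reversal}

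Chenciner and F\'ejoz expected the Hip-Hop minimizers to have the brake symmetry \cite[section 5.2.2]{CF}. For three bodies, Ferrario \cite{F} expected a less symmetric choreographic family to coincide with $P_{12}$. We show that in both cases the symmetry under $t\mapsto-t$ need not be imposed.

\begin{proposition}
Suppose either that $d=N$ and $0<\Omega\le1$, or that $N=3$, $d=1$ and $0<\Omega\le2$. Minimize the action of (\ref{loop}) over all $\pi$-periodic $w$ and all $\pi$-antiperiodic $z$. Up to a time shift and a rotation about the vertical axis (and a translation if $\Omega=2$), the minimizers are those of Theorems~\ref{hiphop} and~\ref{eight}.
\end{proposition}

\begin{proof}
Let $Q$ be the form of the symmetric minimizer $(w,z)$, and let $(\tilde w,\tilde z)$ be any loop of the larger class. We have $Q^h(\tilde w)\ge0$.

Put $\tau=\pi/2$ in the first case and $\tau=2\pi/3$ in the second. The function $t\mapsto\tilde z(t+\tau)-\tilde z(t-\tau)$ is antiperiodic, so it has a zero. After a time shift, this zero is $t=0$. The odd part $\phi$ of $\tilde z$ then vanishes at $\tau$.

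In the first case $\phi$ vanishes on $\frac\pi2\Z$, and $\chi=\phi\cdot\mathrm{sgn}(\sin2t)$ belongs to $\Lambda^v$. In the second case $\phi$ vanishes on $\frac\pi3\Z$, and $\chi=\phi\cdot\mathrm{sgn}(\sin3t)$ is even, $\pi$-periodic and of class $H^1$. In both cases the sign factor is invariant under the shifts $\tau_j$, so $Q^v(\phi)=Q^v(\chi)$. Since $\chi(0)=0$, Lemma~\ref{vertical} gives $Q^v(\phi)>0$ unless $\phi=0$.

By (\ref{id}), $(w,z)$ is a minimizer in the larger class. If $(\tilde w,\tilde z)$ is another, then $\tilde z\in\Lambda^v$, $\tilde w$ is in the complex kernel of $Q^h$, and the distances agree. There are three cases.
\begin{itemize}
\item If $\Omega<W$, Proposition~\ref{horizontal} gives $\tilde w\in\C w$, and a rotation brings $\tilde w$ into $\Lambda^h$.
\item If $d=N$ and $\Omega=1$, then $e^{it}\tilde w=\alpha f+\alpha'g$ with $\alpha,\alpha'\in\C$, and its squared modulus is $f^2+g^2$. This forces $|\alpha|=1$ and $\alpha'=\pm i\alpha$.
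\item If $N=3$ and $\Omega=2$, the even part of $e^{2it}\tilde w$ is constant by Lemma~\ref{vertical}(b). After a translation, Proposition~\ref{dihedral} applies. By parity, $e_1$ is vertical and $e_2$ is horizontal.\qedhere
\end{itemize}
\end{proof}

\paragraph{Remark} Three questions are left open. When $H<V$, we do not determine the exact value of $\Omega$ at which the $N$-gon stops being a minimizer. We do not follow the Hip-Hop family towards its conjectured collision at $\Omega=2$; past $\Omega=1$ its members are no longer expected to be absolute minimizers. Finally, for the Eight families with $N\ge5$, we do not know whether the time reversal can be dropped.

\section{Appendix: positivity of the torsion}

We prove Proposition~\ref{torsion}. In \cite{CF} the torsion is computed for $N\le6$, under a regularity hypothesis. We use the rescaling of the vertical coordinate employed in \cite{CGHLM}.

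Let $\Lambda'\subset\Lambda^v$ be the closed span of the $\cos qt$ with $q\ge3$. Write $z=\varepsilon\hat z$ with $\hat z\in\cos t+\Lambda'$, and put $\mu=\varepsilon^2$. The weights
$$a_j=\bigl(|D_jw|^2+\mu(\delta_j\hat z)^2\bigr)^{-3/2}$$
are defined and analytic for $\mu$ small of either sign. Denote the polar forms of $Q^h$ and $Q^v$ by the same letters, and consider the system
\begin{equation}\label{blowup}
Q^h(w,\cdot)=0\ \text{ on }\Lambda^h,\qquad Q^v(\hat z,\cdot)=0\ \text{ on }\Lambda^v.
\end{equation}
For $\Omega=V$ it has the solution $(w,\hat z,\mu)=(R,\cos t,0)$. Since $V<H$, Lemma~\ref{polygon} shows that both forms are nonnegative at this point, with kernels $\R$ and $\R\cos t$.

\paragraph{Invertibility}
The derivative of (\ref{blowup}) in $(w,\hat z,\mu)$ is Fredholm of index $0$. Let $(w_1,\hat z_1,\mu_1)$ be in its kernel. The variation of $r_j^2$ is
$$\rho_j=2\langle D_jR,D_jw_1\rangle+\mu_1(\delta_j\cos)^2,$$
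and that of $a_j$ is $-\frac32r_j^{-5}\rho_j$. Testing the first linearized equation on $w_1$ and the second on $\cos t$, we get
$$Q^h(w_1)+\frac34\sum_j\int r_j^{-5}\rho_j\langle D_jR,D_jw_1\rangle=0,\qquad \frac34\sum_j\int r_j^{-5}\rho_j(\delta_j\cos)^2=0.$$
Adding $\mu_1/2$ times the second relation to the first gives
$$Q^h(w_1)+\frac38\sum_j\int r_j^{-5}\rho_j^2=0.$$
So $w_1$ is constant and $\rho_1\equiv0$. The function $\delta_1\cos$ vanishes somewhere but not identically, so $w_1=0$ and $\mu_1=0$. Then $\hat z_1\in\ker Q^v\cap\Lambda'=0$.

By the implicit function theorem, the solutions of (\ref{blowup}) near this point form an analytic curve $(w,\hat z,\mu)(\Omega)$. Every nearby solution of Newton's equations with $z\ne0$ comes from this curve. Indeed, its $z$ is in the kernel of a form close to that of the $N$-gon, so the direction of $z$ is close to that of $\cos t$.

\paragraph{The sign of $d\mu/d\Omega$}
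Suppose $d\mu/d\Omega=0$ at $\Omega=V$. Differentiating the first equation of (\ref{blowup}) along the curve, we see that $dw/d\Omega$ and $dR/d\Omega$ solve the same linear equation. Its homogeneous part is injective, by the computation above with $\mu_1=0$. So $dw/d\Omega=dR/d\Omega$. The weights then have the same derivative as those of the $N$-gon, namely $2a_j/V$. The derivative of the second equation, tested on $\cos t$, gives $\sum_j\int a_j(\delta_j\cos)^2=0$, which is absurd. Hence $d\mu/d\Omega\ne0$, and $\Omega$ is an analytic function of $\mu=\varepsilon^2$.

For small $\mu>0$, the solution $(w,\sqrt\mu\,\hat z)$ is simple, by the perturbation argument which ends the proof of Lemma~\ref{simple}. It is therefore a minimizer with $z\ne0$. For $\Omega\le V$ the $N$-gon is simple by Lemma~\ref{polygon}, so it is the only minimizer. Thus $\mu>0$ implies $\Omega>V$, and $\gamma=(d\mu/d\Omega)^{-1}>0$. \qed

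\end{document}
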